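\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Ob}{\overline{\Omega}}

\begin{document}

\title[Total loss of regularity in infinite time for 2D Euler]{Total loss of regularity in infinite time for the 2D incompressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vorticity of a smooth solution of the 2D Euler equations in a periodic channel loses every modulus of continuity as $t\to\infty$, provided only that it is non-constant on one of the walls. Thus, for an open and dense set of smooth data, the vorticity orbit is not precompact in the uniform norm. Moreover, every H\"older norm grows at least like a power of $t$ along a sequence of times. This establishes, in the channel, the uniform-norm version of a conjecture of \v{S}ver\'ak. No symmetry or proximity to a steady state is assumed. In an arbitrary smooth bounded domain the same conclusions hold for an open set of smooth velocities that is dense in $H^2$.
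\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be the periodic channel $\T\times(0,1)$, where $\T=\R/2\pi\mathbb Z$, or a smooth bounded domain of $\R^2$. The velocity $v$ and the pressure $P$ of an ideal fluid filling $\Omega$ satisfy
\begin{equation}\label{euler}
\p_t v+(v\cdot\nabla)v+\nabla P=0,\qquad \operatorname{div}v=0,\qquad v\cdot n|_{\p\Omega}=0,
\end{equation}
and the vorticity $\omega=\p_1v_2-\p_2v_1$ is carried by the fluid,
\begin{equation}\label{vort}
\p_t\omega+v\cdot\nabla\omega=0.
\end{equation}
We ask how much of the regularity of $\omega_0=\omega(0,\cdot)$ the evolution destroys, and for how many data.

For rough data the loss can be immediate. C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} found solutions in $\R^2$ with $\omega_0\in H^\beta$, $0<\beta<1$, that lie outside $H^{\beta'}$ at every positive time whenever $\beta'>(2-\beta)\beta/(2-\beta^2)$. There is thus a \emph{gap} between the regularity of the datum and that of the solution. It is produced by differential rotation acting on specially built, unbounded vorticities. For unbounded vorticity even uniqueness can fail, according to the recent preprints \cite{Choi,Coi,HQSZ}.

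Smooth data stay smooth \cite{Wol,Kato}, so they can lose regularity only as $t\to\infty$. Two conjectures predict that they usually do; see the survey \cite{DE}. Yudovich \cite{Y74,Y00} conjectured that $\nabla\omega$ is unbounded for a substantial set of solutions. \v{S}ver\'ak \cite{Sv} conjectured that the orbit $\{\omega(t)\}$ of a generic bounded vorticity is not precompact in $L^2$. Loss of compactness is a much stronger phenomenon than growth of the gradient. The gradient can be driven to infinity by oscillations of vanishing amplitude, even while all $C^\alpha$ norms with $\alpha<1$ stay bounded. Loss of compactness, in $L^2$ or in the uniform norm, requires an oscillation of \emph{fixed} amplitude to reach arbitrarily small scales.

Growth of derivatives is known for large sets of data. Yudovich \cite{Y74,Y00} and Morgulis, Shnirelman and Yudovich \cite{MSY} obtained it from monotone quantities on the boundary. Koch \cite{Koch} converted stretching by the flow map into instability in H\"older norms. Drivas and Elgindi \cite{DE} and Drivas, Elgindi and Jeong \cite{DEJ} proved generic growth near stable steady states. Recently Alazard and Said \cite{AS} proved that on $\T^2$ a dense $G_\delta$ set of vorticities in $W^{1,p}$, $p>2$, or in $H^s$, $s>1$, generates solutions that are unbounded in that same space. No gap is asserted there.

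Loss of compactness, on the other hand, has been established in special regimes. These include neighbourhoods of stable steady states \cite{Nad,DEJ}, symmetric configurations such as that of Kiselev and \v{S}ver\'ak \cite{KS}, and the Gevrey perturbations of shear flows that undergo inviscid damping \cite{BM,IJ}. We are not aware of an earlier result that gives it, even in the uniform norm, for a dense set of smooth data in a compact domain.

In this paper we prove loss of compactness in the uniform norm for all smooth data in the channel outside an explicit closed subspace of infinite codimension. The gap is total: the datum may be analytic, and no modulus of continuity survives.

\subsection{Main results}

Throughout, $v_0$ is divergence free and tangent to $\p\Omega$, and $\omega_0$ is Lipschitz on $\Ob$.

\begin{thm}[Total loss of regularity in the channel]\label{thm:channel}
Let $\Omega=\T\times(0,1)$, and suppose that $\omega_0$ is non-constant on at least one of the two walls. Then the following hold.
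\begin{itemize}
\item[(i)] The orbit $\{\omega(t):t\ge0\}$ is not precompact in $C(\Ob)$. More precisely, there are $\varepsilon>0$, times $t_j\to\infty$, and points $z_j\in\Ob$, $\zeta_j\in\p\Omega$ such that
\[
|z_j-\zeta_j|\to0,\qquad |\omega(t_j,z_j)-\omega(t_j,\zeta_j)|\ge\varepsilon .
\]
\item[(ii)] For every $\alpha\in(0,1)$ there is $c>0$ such that
\[
\sup_{0\le t\le T}\|\omega(t)\|_{C^\alpha}\ge c\,T^{\alpha^2/(3-\alpha)}\qquad\text{for all }T\ge1 .
\]
\item[(iii)] $\limsup_{t\to\infty}\|\omega(t)\|_{H^1}=\infty$.
\end{itemize}
\end{thm}

The hypothesis defines an open and dense set of vorticities in $C^k$ for $1\le k\le\infty$, in $H^s$ for $s>2$, and in spaces of analytic functions. It cannot be omitted, as shear flows show.

Theorem~\ref{thm:channel} is a special case of a criterion that is valid in every domain. Let $\tau$ be the unit tangent to $\p\Omega$ that leaves $\Omega$ on the left. Let $\kappa$ be the curvature of $\p\Omega$, with $\kappa=1$ for the unit disc. We call
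\begin{equation}\label{sigma}
\sigma:=\omega-2\kappa\,v\cdot\tau\qquad\text{on }\p\Omega
\end{equation}
the \emph{twist}. It is the vorticity seen from a frame that follows a boundary particle and turns with the tangent. We write $\Phi_t$ for the flow of $v$.

\begin{thm}[Total loss of regularity at a twisting boundary]\label{thm:general}
Suppose that $\omega_0$ is non-constant on a closed arc $\Gamma\subset\p\Omega$, and that
\begin{equation}\label{hyp}
\inf\big\{|\sigma(t,\zeta)|:t\ge0,\ \zeta\in\Phi_t(\Gamma)\big\}>0 .
\end{equation}
Then \textup{(i)--(iii)} hold, and in \textup{(i)} one can take $\zeta_j\in\Phi_{t_j}(\Gamma)$.
\end{thm}

On a flat wall $\sigma=\omega$ is conserved along trajectories. On a curved wall, \eqref{hyp} can often be read off from the datum.

\begin{corollary}\label{cor:domains}
\textup{(a)} Let $\Omega$ be any smooth bounded domain. Among smooth initial velocities, \textup{(i)--(iii)} hold on a set that is open for the norm $\|v_0\|_{L^2}+\|\omega_0\|_{L^\infty}$ and dense for the norm $\|v_0\|_{H^2}$.

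\textup{(b)} Let $\Omega$ be the unit disc. Then \textup{(i)--(iii)} hold whenever $\omega_0$ is non-constant on $\p\Omega$ and attains its maximum or its minimum over $\Ob$ at a point of $\p\Omega$.
\end{corollary}

We do not prove \v{S}ver\'ak's conjecture in its original $L^2$ form, since our argument gives no lower bound on the area that is mixed. We also do not obtain density in $C^\infty$ when the boundary is curved, and the method says nothing about the torus. We do not expect the exponent in (ii) to be sharp.

\subsection{Ideas of the proof}

Consider the wall $\{y=0\}$ of the channel, and suppose that $\omega$ has a modulus of continuity that is uniform in time. This does not bound $\nabla v$. It does, however, control the difference between the horizontal velocity at height $y$ and the slip velocity directly below. After reflection across the wall this is a second difference, and we obtain
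\[
v_1(t,x,y)-v_1(t,x,0)=-\big(\omega(t,x,0)+o(1)\big)\,y\qquad\text{as }y\to0,
\]
uniformly in $t$ (Lemma~\ref{lem:twist}). Above a material arc on which $\omega<0$ there is therefore a layer, of fixed thickness $h$, in which the fluid always overtakes the particles on the wall.

After a finite time the level lines of $\omega$ near a suitable wall particle $(a(t),0)$ lean forward over it. This is the boundary mechanism of \cite{Y74,Y00,MSY}. We can then draw a short segment $\ell$ that starts on the wall behind the particle, ends above it, and carries vorticity different from that of the particle. We would like the shear to press $\ell$ against the wall. The difficulty is that nothing is known about the flow above the layer. Fluid may leave the layer, travel backwards, and re-enter underneath $\ell$.

To deal with this we replace the flow above the layer by an artificial one, in which the fluid overtakes the wall at \emph{every} height. In the new flow the pocket under $\ell$ can only drain across the vertical line $x=a(t)$. Consequently the height $Y(t)$ of the lowest point at which the image of $\ell$ meets this line satisfies $\int Y^2\dd t<\infty$.

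It remains to show that the particle found at this lowest point is a particle of the true flow. Its action $\int(y\dot x-K)\dd t$, where $K$ is the artificial stream function, is bounded by the area of a region that lies inside a transported triangle. The action is thus small, however long the time interval. But the integrand is bounded below by a multiple of $y^2$, so a visit to the top of the layer would cost too much action. The selected particle therefore never meets the artificial part of the flow (Lemma~\ref{lem:action}). It carries its vorticity to distance $Y(t)$ from the wall particle, and this contradicts the modulus of continuity.

The draining argument is modelled on Birkhoff's treatment of invariant curves of twist maps \cite{Bir}. Singling out an intersection point by its action is in the spirit of Aubry--Mather theory \cite{Mat} and of the graph selectors of Chaperon and Sikorav \cite{Cha}. We use no results from these theories.

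\subsection{Outline of the paper}

Section~\ref{sec:prelim} fixes notation and introduces area-preserving coordinates at the boundary. Section~\ref{sec:est} contains the estimate on the velocity and the lemma on trajectories of small action. Theorem~\ref{thm:general} is proved in Section~\ref{sec:growth}. Theorem~\ref{thm:channel} and Corollary~\ref{cor:domains} are deduced in Section~\ref{sec:loss}.

\section{Notation and preliminaries}\label{sec:prelim}

The constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on $\Omega$, on $v_0$ and on the arc $\Gamma$. They never depend on time.

We use the following classical facts \cite{Wol,Kato,MP}. If $\omega_0$ is Lipschitz, then \eqref{euler} has a unique global solution $v\in C([0,\infty);C^1(\Ob))$. The maps $\Phi_t$ are area-preserving $C^1$ diffeomorphisms of $\Ob$ that preserve each boundary component, and $\omega(t,\Phi_t(z))=\omega_0(z)$. The quantities $\|v(t)\|_{L^2}$ and $\|\omega(t)\|_{L^p}$ are conserved. The elliptic estimate $\|v\|_{W^{1,4}}\lesssim\|\omega\|_{L^4}+\|v\|_{L^2}$ then gives
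\begin{equation}\label{vbound}
\sup_{t\ge0}\|v(t)\|_{L^\infty}\le C_\Omega\big(\|\omega_0\|_{L^4}+\|v_0\|_{L^2}\big),
\end{equation}
where $C_\Omega$ depends only on $\Omega$.

Let $\Sigma$ be a component of $\p\Omega$. There is a smooth, conformal, orientation-preserving embedding
\[
f:\T\times[0,\eta_0]\to\Ob,\qquad f(\T\times\{0\})=\Sigma .
\]
For the channel, take $f(x,\eta)=(x,\eta)$ or $f(x,\eta)=(-x,1-\eta)$. For a planar domain, take $f(x,\eta)=F(e^{i(x+i\eta)})$, where $F$ maps the unit disc conformally onto the component of $\widehat{\mathbb C}\setminus\Sigma$ that contains $\Omega$. By the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{Pom}, $F$ extends smoothly to the unit circle with non-vanishing derivative. We regard functions of $x\in\T$ as periodic functions on $\R$.

Set $\lambda=|f'|^2$ and $\lambda_0(x)=\lambda(x,0)$. On $\Sigma$ we have $\kappa=|f'|^{-1}\p_x\arg f'$, and $\p_x\arg f'=-\p_\eta\log|f'|$ by the Cauchy--Riemann equations. Hence
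\begin{equation}\label{lambda}
\lambda(x,\eta)=\lambda_0\big(1-2\kappa\sqrt{\lambda_0}\,\eta+O(\eta^2)\big).
\end{equation}

Near $\Sigma$ write $v=(\p_2\psi,-\p_1\psi)$ with $\psi=0$ on $\Sigma$, and let $\Psi=\psi\circ f$. Then
\begin{equation}\label{Psi}
-\Delta\Psi=\lambda\,\omega\circ f,\qquad \Psi|_{\eta=0}=0,\qquad \p_\eta\Psi|_{\eta=0}=\sqrt{\lambda_0}\;v\cdot\tau .
\end{equation}
We replace $\eta$ by the coordinate
\begin{equation}\label{y}
y=\int_0^\eta\lambda(x,\eta')\dd\eta'=\lambda_0\eta+O(\eta^2).
\end{equation}
The coordinates $(x,y)\in\T\times[0,y_0]$ are smooth, and the area form is $\mathrm dx\wedge\mathrm dy$. Let $H(t,x,y)$ and $\theta(t,x,y)$ denote $\psi$ and $\omega$ in these coordinates. Near $\Sigma$ the fluid particles solve
\begin{equation}\label{ham}
\dot x=H_y,\qquad \dot y=-H_x,
\end{equation}
and $\theta$ is constant along them. The function $H$ vanishes at $y=0$, and it is continuous together with its spatial derivatives up to order two. By \eqref{vbound} there is $A>0$ with $|H_x|\le A$ for all times. We set
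\[
U(t,x):=H_y(t,x,0),
\]
and we call a solution of $\dot a=U(t,a)$ a \emph{wall trajectory}.

\section{Velocity and trajectory estimates}\label{sec:est}

\subsection{The twist estimate}

The quantity $H/y$ is the mean of $\dot x$ below height $y$. We show that its vertical derivative is determined by $\sigma$ wherever $\omega$ oscillates little. It is essential that no logarithm appears in the error.

\begin{lemma}\label{lem:twist}
There are $c_0,C_0>0$ with the following property. Let $t\ge0$, $x_0\in\R$, $\zeta=f(x_0,0)$ and $0<\rho\le c_0$. Suppose that $|\omega(t,z)-\omega(t,\zeta)|\le\epsilon$ for all $z\in\Ob$ with $|z-\zeta|\le\rho$. Then, for $0<y\le c_0\rho$,
\begin{equation}\label{twistest}
\left|\p_y\Big(\frac Hy\Big)(t,x_0,y)+\frac{\sigma(t,\zeta)}{2\lambda_0(x_0)}\right|\le C_0\Big(\epsilon+\rho+\frac y\rho\Big).
\end{equation}
\end{lemma}

\begin{proof}
We omit $t$ and translate so that $x_0=0$. Let $g=\lambda\,\omega\circ f$ and $g_0=g(0,0)$. Let $B$ be the disc of radius $\eta_0$ about the origin of the $(x,\eta)$ plane. On the upper half of $B$ define
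\[
\varphi=\Psi+\tfrac12g_0\eta^2,\qquad \tilde g=g-g_0,
\]
and extend both to $B$ as odd functions of $\eta$. Since $\varphi$ vanishes at $\eta=0$, we have $\varphi\in C^1(B)$ and $-\Delta\varphi=\tilde g$ in $B$. Both $\varphi$ and $\tilde g$ are bounded uniformly in time. Moreover $|\tilde g|\lesssim\epsilon+\rho$ on the disc of radius $\rho'=c\rho$, if $c$ is small.

Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1=-\frac1{2\pi}\log|\cdot|*(\tilde g\,1_B)$. Both terms are odd in $\eta$, so their $\eta$-derivatives are even. Let $0<\eta\le\rho'/2$. The function $\varphi_2$ is harmonic and uniformly bounded in $B$, so evenness gives
\[
|\p_\eta\varphi_2(0,\eta)-\p_\eta\varphi_2(0,0)|\lesssim\eta^2 .
\]
For $\varphi_1$, put $G(w)=-w_2/(2\pi|w|^2)$ and $e=(0,1)$. Evenness gives
\[
2\big(\p_\eta\varphi_1(0,\eta)-\p_\eta\varphi_1(0,0)\big)=\int_B\big[G(\eta e-w)+G(-\eta e-w)-2G(-w)\big]\tilde g(w)\dd w .
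\]
The bracket is $O(\eta^2|w|^{-3})$ for $|w|\ge2\eta$, and its absolute value has integral $O(\eta)$ over $|w|\le2\eta$. The region $|w|\le\rho'$ therefore contributes $O((\epsilon+\rho)\eta)$, and the rest contributes $O(\eta^2/\rho)$. Altogether,
\[
\p_\eta\Psi(0,\eta)=\p_\eta\Psi(0,0)-\lambda_0\,\omega(\zeta)\,\eta+O\big((\epsilon+\rho+\eta/\rho)\,\eta\big).
\]
Now $H_y=\p_\eta\Psi/\lambda$. Using \eqref{lambda}, \eqref{Psi} and \eqref{y}, we find
\[
H_y(0,y)=U-\big(\omega-2\kappa\,v\cdot\tau\big)(\zeta)\,\frac y{\lambda_0}+O\big((\epsilon+\rho+y/\rho)\,y\big)
\]
for $0<y\le c_0\rho$. Inserting this in the identity
\[
y^2\,\p_y(H/y)=yH_y-H=\int_0^y\big(H_y(0,y)-H_y(0,y')\big)\dd y'
\]
gives \eqref{twistest}.
\end{proof}

Letting $y\to0$ and then $\rho\to0$ in \eqref{twistest}, at a fixed time, we obtain
\begin{equation}\label{Hyy}
H_{yy}=-\sigma/\lambda_0\qquad\text{at }y=0 .
\end{equation}

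\subsection{Trajectories of small action}

The next lemma is the core of the paper. It is purely kinematic. Its smallness condition involves neither the length of the time interval nor any upper bound on $\nabla^2H$.

\begin{lemma}\label{lem:action}
Let $b,h,A>0$ and $t_1<T$. Let $H$ be defined on $[t_1,T]\times\R\times[0,2h]$, periodic in $x$, and continuous together with its spatial derivatives up to order two. Assume that $H=0$ at $y=0$ and that $|H_x|\le A$. Let $a_-<a$ be two wall trajectories such that
\begin{equation}\label{twist}
\p_y(H/y)\ge b\qquad\text{for } t\in[t_1,T],\quad a_-(t)\le x\le a(t),\quad 0<y\le2h .
\end{equation}
Suppose that $\delta:=a(t_1)-a_-(t_1)$ satisfies
\begin{equation}\label{small}
\delta\le\frac h2,\qquad \delta^2<\frac{bh^3}{8A},
\end{equation}
and let $\ell$ be the segment from $(a_-(t_1),0)$ to $(a(t_1),\delta)$.

Then there is a measurable function $Y:(t_1,T]\to(0,h)$ such that
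\begin{equation}\label{Yint}
\int_{t_1}^TY(t)^2\dd t\le\frac{\delta^2}b,
\end{equation}
and such that, for every $t\in(t_1,T]$, some solution of \eqref{ham} on $[t_1,t]$ starts on $\ell$, stays in $\{y<h\}$, and ends at $(a(t),Y(t))$.
\end{lemma}

\begin{proof}
We may take $t_1=0$.

\smallskip\noindent\emph{The modified flow.}
Choose a smooth $\chi:[0,\infty)\to[0,2h]$ with $0\le\chi'\le1$, such that $\chi(y)=y$ for $y\le h$ and $\chi$ is constant for $y\ge2h$. Let $m=H/y$, extended by $m=U$ at $y=0$. On the closed half-plane $\{y\ge0\}$ define
\[
k(t,x,y)=m\big(t,x,\chi(y)\big)+b\big(y-\chi(y)\big),\qquad K=y\,k .
\]
Then $K=H$ for $y\le h$, the function $K$ has the same regularity as $H$, and $|\nabla K|$ grows at most linearly in $y$. Hence the system $\dot x=K_y$, $\dot y=-K_x$ generates area-preserving $C^1$ diffeomorphisms $\phi_t$, $0\le t\le T$, of the closed half-plane. They preserve the wall, and their wall trajectories are those of $H$.

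In the strip $S_t=\{a_-(t)\le x\le a(t),\ y>0\}$, the assumption \eqref{twist} gives $k_y=\chi'm_y+b(1-\chi')\ge b$. In particular $k\ge U+by$ there. It follows that, at all heights,
\begin{equation}\label{two}
K_y-U\ge2by\qquad\text{and}\qquad yK_y-K=y^2k_y\ge by^2\qquad\text{in }S_t .
\end{equation}
Let $(x(t),y(t))$ be a trajectory of $\phi_t$ with $y>0$. By the first inequality, the function $x(t)-a(t)$ has a positive derivative at each of its zeros, and so does $x(t)-a_-(t)$. Therefore:
\begin{itemize}
\item[$(*)$] A trajectory with $y>0$ meets each of the moving lines $x=a_-(t)$ and $x=a(t)$ at most once, and crosses it from left to right.
\end{itemize}

\smallskip\noindent\emph{Definition of $Y$ and proof of \eqref{Yint}.}
Let $D$ be the open triangle with vertices $(a(0)-\delta,0)$, $(a(0),\delta)$ and $(a(0)+\delta,0)$. Its left side is $\ell$ and its area is $\delta^2$. Put $D_t=\phi_t(D)$ and
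\[
Y(t)=\sup\big\{y>0:\{a(t)\}\times(0,y)\subset D_t\big\}.
\]
The union of $D$ with the interior of its base is relatively open in the closed half-plane, and it contains $(a(0),0)$. Hence $0<Y(t)<\infty$, the function $Y$ is lower semicontinuous, and $(a(t),Y(t))\in\p D_t$.

Consider the $C^1$ map
\[
(t,y)\mapsto\phi_t^{-1}(a(t),y)
\]
on the open set $\{0<t<T,\ 0<y<Y(t)\}$. It takes values in $D$, and it is injective by $(*)$. Its partial derivatives are the images of the vectors $(\dot a-K_y,K_x)$ and $(0,1)$ under a matrix of determinant one. The absolute value of its Jacobian is therefore $K_y-\dot a$, which is at least $2by$ by \eqref{two}. Changing variables,
\[
\delta^2=|D|\ge\int_0^T\!\!\int_0^{Y(t)}2by\dd y\dd t=b\int_0^TY(t)^2\dd t .
\]

\smallskip\noindent\emph{The action of the selected trajectory.}
Fix $t\in(0,T]$, and let $z(s)=(x(s),y(s))$, $0\le s\le t$, be the trajectory of the modified flow that ends at $(a(t),Y(t))$. Then $z(0)\in\p D$ and $y(0)>0$. By $(*)$ we have $x(s)<a(s)$ for $s<t$. In particular $z(0)\in\ell$, so $x(0)>a_-(0)$. Using $(*)$ once more,
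\begin{equation}\label{instrip}
z(s)\in S_s\qquad\text{for }0\le s\le t .
\end{equation}

Let $\gamma_0$ be the part of $\ell$ from $(a_-(0),0)$ to $z(0)$, and let $\gamma_s=\phi_s(\gamma_0)$. Integrating by parts along $\gamma_s$, we get
\[
\frac{\mathrm d}{\mathrm ds}\int_{\gamma_s}y\dd x=\int_{\gamma_s}\big(-K_x\dd x+y\dd K_y\big)=\int_{\gamma_s}\mathrm d\big(yK_y-K\big)=(yK_y-K)(s,z(s)),
\]
because $yK_y-K$ vanishes at the endpoint on the wall. Also $\int_{\gamma_0}y\dd x\ge0$. Hence \eqref{two} and \eqref{instrip} imply
\begin{equation}\label{act1}
b\int_0^ty(s)^2\dd s\le\int_{\gamma_t}y\dd x .
\end{equation}

Close up $\gamma_t$ by adding the vertical segment from $z(t)$ down to $(a(t),0)$, and then the piece of wall from $(a(t),0)$ back to $(a_-(t),0)$. The simple arc $\gamma_t$ lies in $\p D_t$ and touches the wall only at its initial point. The interior of the vertical segment lies in $D_t$, by the definition of $Y(t)$. We have thus formed a piecewise $C^1$ Jordan curve contained in $\overline{D_t}$. The set $\R^2\setminus\overline{D_t}$ is connected and unbounded, so the region enclosed by this curve also lies in $\overline{D_t}$. The form $y\dd x$ vanishes on the two added segments. Green's formula and \eqref{act1} now yield
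\begin{equation}\label{act2}
b\int_0^ty(s)^2\dd s\le|\overline{D_t}|=\delta^2 .
\end{equation}

\smallskip\noindent\emph{The selected trajectory stays low.}
We have $y(0)\le\delta\le h/2$, and $|\dot y|\le A$ as long as $y\le h$. If $y(s)$ reached the value $h$, it would first spend a time at least $h/(2A)$ in the interval $[h/2,h]$. The left side of \eqref{act2} would then be at least $bh^3/(8A)$, contrary to \eqref{small}. Thus $y(s)<h$ on $[0,t]$. Since $K=H$ in that region, $z$ solves \eqref{ham}.
\end{proof}

\section{Growth at a twisting boundary}\label{sec:growth}

In this section we prove Theorem~\ref{thm:general}. We use the coordinates of Section~\ref{sec:prelim} near the component $\Sigma$ that contains $\Gamma$. The arc $\Phi_t(\Gamma)$ corresponds to an interval $[p(t),q(t)]$ whose endpoints are wall trajectories. For $0<T\le\infty$ we define the modulus of continuity at the moving arc,
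\[
\mu_T(r)=\sup\big\{|\omega(t,z)-\omega(t,\zeta)|:\ 0\le t\le T,\ \zeta\in\Phi_t(\Gamma),\ z\in\Ob,\ |z-\zeta|\le r\big\}.
\]

\subsection{Step 1 - a layer with uniform twist}

By \eqref{hyp} and continuity, $\sigma$ has a single sign on the moving arc. If this sign is positive, we replace $H(t,x,y)$ by $-H(t,-x,y)$ and $\theta(t,x,y)$ by $\theta(t,-x,y)$, and we relabel $p$ and $q$. This preserves \eqref{ham}, and it reverses the signs of $\p_y(H/y)$ and $H_{yy}$. In either case \eqref{twistest} and \eqref{Hyy} then hold on the arc with $-|\sigma|$ in place of $\sigma$.

Fix $b>0$ such that $|\sigma|/\lambda_0\ge4b$ on the moving arc. Then
\begin{equation}\label{walltwist}
H_{yy}(t,x,0)\ge4b\qquad\text{for }t\ge0,\quad p(t)\le x\le q(t).
\end{equation}
Fix $c_1\in(0,1)$ such that $4C_0c_1\le b$ and $2c_1\le\min(c_0,y_0)$. Suppose that $T$ and $\rho$ satisfy
\begin{equation}\label{assume}
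0<\rho\le c_1,\qquad\mu_T(\rho)\le c_1,
\end{equation}
and put $h=c_1\rho$. For $y\le2h$ the right side of \eqref{twistest} is at most $4C_0c_1\le b$. Therefore
\begin{equation}\label{layer}
\p_y(H/y)\ge b\qquad\text{for }0\le t\le T,\quad p(t)\le x\le q(t),\quad0<y\le2h .
\end{equation}

\subsection{Step 2 - the level lines lean forward}

This step does not use \eqref{assume}.

\begin{lemma}\label{lem:tilt}
There are a wall trajectory $a(t)\in(p(t),q(t))$, a time $t_1>0$, and constants $c_2,\delta_0>0$, such that $a(t_1)-\delta_0>p(t_1)$ and
\begin{equation}\label{tilt}
|\theta(t_1,a(t_1)-\xi,y)-\theta_*|\ge c_2(\xi+y)\qquad\text{for }\xi,y\ge0,\quad\xi+y\le\delta_0 .
\end{equation}
Here $\theta_*$ is the constant value of $\theta(t,a(t),0)$.
\end{lemma}

\begin{proof}
Since $H_{xx}=0$ on the wall, the differential of the flow of \eqref{ham} at a point $(x,0)$ has the form
\[
\begin{pmatrix}J&\beta\\0&J^{-1}\end{pmatrix},\qquad \dot J=H_{xy}J,\qquad \dot\beta=H_{xy}\beta+H_{yy}J^{-1}.
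\]
The coefficients are evaluated along the wall trajectory from $x$, and $J=1$, $\beta=0$ at $t=0$. For $x\in[p(0),q(0)]$, the bound \eqref{walltwist} gives
\begin{equation}\label{beta}
\frac{\beta(t,x)}{J(t,x)}=\int_0^tH_{yy}J^{-2}\dd s\ge4b\int_0^tJ(s,x)^{-2}\dd s .
\end{equation}

We claim that the last integral tends to infinity for almost every $x$. If it stays bounded at some $x$, then Jensen's inequality gives
\[
\frac1t\int_0^tJ(s,x)\dd s\ge\Big(\frac1t\int_0^tJ(s,x)^{-2}\dd s\Big)^{-1/2}\longrightarrow\infty .
\]
On the other hand, $J(s,\cdot)$ is the derivative of a diffeomorphism of $\T$, so the left side has integral $2\pi$ over $x\in\T$. Fatou's lemma proves the claim.

The function $\theta(0,\cdot,0)$ is Lipschitz and non-constant on $[p(0),q(0)]$. It therefore has a non-zero derivative on a set of positive measure. Choose $a(0)\in(p(0),q(0))$ at which it has a derivative $d\ne0$ and at which the integral in \eqref{beta} diverges. We treat the case $d>0$; otherwise apply the argument to $-\theta$. Let $L>0$ be a Lipschitz constant of $\theta(0,\cdot,\cdot)$. Choose $t_1$ so that $J=J(t_1,a(0))$ and $\beta=\beta(t_1,a(0))$ satisfy $d\beta\ge2LJ$.

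Let $\xi,y\ge0$ be small. The particle that is at $(a(t_1)-\xi,y)$ at time $t_1$ started from
\[
\big(a(0)-J^{-1}\xi-\beta y,\ Jy\big)+o(\xi+y).
\]
Using the Lipschitz bound vertically and differentiability along the wall, we get
\[
\begin{split}
\theta(t_1,a(t_1)-\xi,y)-\theta_*&\le-d\,(J^{-1}\xi+\beta y)+LJy+o(\xi+y)\\
&\le-dJ^{-1}\xi-LJy+o(\xi+y).
\end{split}
\]
This gives \eqref{tilt} with $c_2=\frac12\min(dJ^{-1},LJ)$ and $\delta_0$ small.
\end{proof}

\subsection{Step 3 - transfer of a fixed oscillation to small scales}

\begin{lemma}\label{lem:transfer}
There are $c_3,C>0$ such that, if $2t_1\le T<\infty$ and \eqref{assume} holds, then
\begin{equation}\label{transfer}
\mu_T\big(C\delta\,T^{-1/2}\big)\ge c_2\delta,\qquad\text{where }\delta=c_3\rho^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Recall that $h=c_1\rho$ and $\rho<1$. We can therefore fix $c_3$, independently of $\rho$ and $T$, so that $\delta\le\delta_0$ and \eqref{small} holds. Let $a_-$ be the wall trajectory with $a_-(t_1)=a(t_1)-\delta$. Wall trajectories do not cross, so $p<a_-<a<q$ at all times. Thus \eqref{layer} implies \eqref{twist}, and Lemma~\ref{lem:action} applies on $[t_1,T]$.

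By \eqref{tilt} we have $|\theta(t_1,\cdot)-\theta_*|\ge c_2\delta$ on $\ell$. The trajectories given by Lemma~\ref{lem:action} are fluid trajectories, and so they conserve $\theta$. Hence
\[
|\theta(t,a(t),Y(t))-\theta(t,a(t),0)|\ge c_2\delta\qquad\text{for every }t\in(t_1,T].
\]
By \eqref{Yint} there is such a $t$ with $Y(t)^2\le\delta^2/(b(T-t_1))\le2\delta^2/(bT)$. The two corresponding points of $\Ob$ are at distance $O(Y(t))$ from each other, and the second belongs to $\Phi_t(\Gamma)$. This proves \eqref{transfer}.
\end{proof}

\subsection{Step 4 - loss of compactness and growth of norms}\leavevmode

\smallskip\noindent\emph{Proof of} (i).
Suppose that $\mu_\infty(r)\to0$ as $r\to0$. Then a single $\rho$ satisfies \eqref{assume} for all $T$. Letting $T\to\infty$ in \eqref{transfer} with this $\rho$ gives $c_2\delta\le0$, which is absurd.

Hence $\lim_{r\to0}\mu_\infty(r)>0$, and we obtain $\varepsilon$, $t_j$, $z_j$ and $\zeta_j\in\Phi_{t_j}(\Gamma)$ as in (i). Since $\omega$ is uniformly continuous on $[0,T]\times\Ob$ for each finite $T$, necessarily $t_j\to\infty$. The orbit is not equicontinuous, so it is not precompact in $C(\Ob)$.

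\smallskip\noindent\emph{Proof of} (ii).
Here the constants may also depend on $\alpha$. Let
\[
N=\sup_{0\le t\le T}\|\omega(t)\|_{C^\alpha}\ge\|\omega_0\|_{L^\infty}>0 .
\]
It is enough to consider $T\ge2t_1$. Since $\mu_T(r)\le Nr^\alpha$, condition \eqref{assume} holds for $\rho=cN^{-1/\alpha}$, with $c$ small and independent of $T$. Then $\delta$ is a constant multiple of $N^{-3/(2\alpha)}$, and \eqref{transfer} gives $\delta\lesssim N\delta^\alpha T^{-\alpha/2}$. Therefore
\[
T^{\alpha/2}\lesssim N\delta^{\alpha-1}\lesssim N^{1+\frac{3(1-\alpha)}{2\alpha}}=N^{\frac{3-\alpha}{2\alpha}},
\]
which is (ii).

\smallskip\noindent\emph{Proof of} (iii).
The space $H^1$ does not embed in $C(\Ob)$, so we combine (i) with transport and with Lebesgue's classical argument on circles. As $\p\Omega$ is smooth, there is $r_1>0$ such that, for all $z\in\Ob$ and $0<r\le r_1$, the sets $\p B(z,r)\cap\Ob$ and $B(z,r)\cap\Ob$ are connected, and the latter has area at least $r^2$. Decrease $r_1$ so that $|\omega_0(z)-\omega_0(z')|\le\varepsilon/3$ whenever $|z-z'|\le r_1$. Define
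\[
E_j=\Phi_{t_j}\big(B(\Phi_{t_j}^{-1}(z_j),r_1)\cap\Ob\big),\qquad E_j'=\Phi_{t_j}\big(B(\Phi_{t_j}^{-1}(\zeta_j),r_1)\cap\Ob\big).
\]
These sets are connected, and they contain $z_j$ and $\zeta_j$ respectively. Each has area at least $r_1^2$, so neither is contained in $B(\zeta_j,r_1/2)$. The values of $\omega(t_j)$ on $E_j$ differ from its values on $E_j'$ by at least $\varepsilon/3$.

Every circle $\p B(\zeta_j,r)$ with $|z_j-\zeta_j|<r<r_1/2$ meets both sets. For almost every such $r$, the Cauchy--Schwarz inequality gives
\[
\frac{\varepsilon^2}9\le2\pi r\int_{\p B(\zeta_j,r)\cap\Ob}|\nabla\omega(t_j)|^2 .
\]
Dividing by $2\pi r$ and integrating in $r$, we conclude that
\[
\|\nabla\omega(t_j)\|_{L^2}^2\ge\frac{\varepsilon^2}{18\pi}\log\frac{r_1}{2|z_j-\zeta_j|}\longrightarrow\infty .
\]
This completes the proof of Theorem~\ref{thm:general}. \qed

\section{Loss of regularity for open sets of data}\label{sec:loss}

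It remains to verify \eqref{hyp}. We use the following observation.
\begin{itemize}
\item[$(**)$] Let $g$ be continuous and non-constant on a closed curve $\Sigma$, and let $M<\max_\Sigma g$. Then there is a closed arc on which $g$ is non-constant and $g>M$.
\end{itemize}
This is clear if $g>M$ on all of $\Sigma$. Otherwise $g$ tends to $M$ at the ends of any component of $\{g>M\}$, and a large enough closed subarc of that component will do.

\begin{proof}[Proof of Theorem~\ref{thm:channel}]
Let $\Sigma$ be a wall on which $\omega_0$ is non-constant. Apply $(**)$ with $M=0$ to $\omega_0$ or to $-\omega_0$. We obtain a closed arc $\Gamma$ on which $\omega_0$ is non-constant and does not vanish. Since $\kappa=0$, we have $\sigma(t,\Phi_t(\zeta))=\omega_0(\zeta)$ for $\zeta\in\Gamma$. So \eqref{hyp} holds, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:domains}]
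(a) Fix a boundary component $\Sigma$. Let $\mathcal O$ be the set of smooth initial velocities for which $\omega_0$ is non-constant on $\Sigma$ and
\[
\max_\Sigma|\omega_0|>M(v_0):=2\|\kappa\|_{L^\infty}C_\Omega\big(\|\omega_0\|_{L^4}+\|v_0\|_{L^2}\big).
\]
This set is open for the norm $\|v_0\|_{L^2}+\|\omega_0\|_{L^\infty}$. If $v_0\in\mathcal O$, then $(**)$ gives a closed arc on which $\omega_0$ is non-constant and $|\omega_0|>M(v_0)$. By \eqref{vbound} we have $|2\kappa\,v\cdot\tau|\le M(v_0)$ at all times, so \eqref{hyp} holds.

To prove density, let $v_0$ be smooth and fix $\zeta\in\Sigma$. Points have zero $H^1$ capacity in the plane. Hence there are $g_j\in C^\infty(\Ob)$, supported in a fixed small disc about $\zeta$, with $\|g_j\|_{H^1}\to0$ and $g_j(\zeta)\to\infty$. Solve $-\Delta\psi_j=g_j$ with $\psi_j=0$ on $\p\Omega$, and put $w_j=(\p_2\psi_j,-\p_1\psi_j)$. Then $\|w_j\|_{H^2}\to0$, and $M(v_0+w_j)$ stays bounded. The vorticity of $v_0+w_j$ is $\omega_0+g_j$, so $v_0+w_j\in\mathcal O$ for large $j$.

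(b) We treat the maximum; the minimum is symmetric. Let $\omega_{\max}=\max_{\Ob}\omega_0$. In the unit disc, Green's formula gives
\[
v\cdot\tau(t,\zeta)=\int_\Omega\mathcal P(z,\zeta)\,\omega(t,z)\dd z,\qquad \mathcal P(z,\zeta)=\frac{1-|z|^2}{2\pi|z-\zeta|^2}.
\]
Testing this on a rigid rotation shows that $\int_\Omega\mathcal P(z,\zeta)\dd z=1/2$. Since $|z-\zeta|\le2$,
\[
\omega_{\max}-2\,v\cdot\tau=2\int_\Omega\mathcal P\,(\omega_{\max}-\omega)\dd z\ge\frac1{4\pi}\int_\Omega(1-|z|^2)\big(\omega_{\max}-\omega(t,z)\big)\dd z=:e_0 .
\]
By conservation of angular momentum, $e_0$ does not depend on $t$. It is positive because $\omega_0$ is not constant. By $(**)$ there is a closed arc $\Gamma$ on which $\omega_0$ is non-constant and $\omega_0>\omega_{\max}-e_0/2$. Then $\sigma\ge e_0/2$ on $\Phi_t(\Gamma)$ for all $t\ge0$, and Theorem~\ref{thm:general} applies.
\end{proof}

\end{document}
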